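# Densest subhypergraphs and supermodular maximization at the log-density threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $r\ge2$ and $\varepsilon>0$, we give deterministic polynomial-time algorithms for hypergraphs of rank $r$ that approximate Densest $k$-Subhypergraph within $O(n^{(r-1)/4+\varepsilon})$ and Minimum $p$-Union within $O(n^{(\sqrt r-1)/(\sqrt r+1)+\varepsilon})$. Both exponents match the known Sherali–Adams integrality gaps and are optimal under the Hypergraph Dense-versus-Random conjecture. They were previously attained only for graphs. The first ratio extends to $r$-decomposable supermodular functions, under a knapsack constraint or under cardinality and connectivity constraints. All of this rests on one structural lemma. The lemma also gives an $O(n^\varepsilon)$-approximation for injective norms of nonnegative tensors, and an unconditionally optimal exponent for multilinear maximization under oracle constraints.

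## 1. Introduction

A weighted hypergraph of rank $r$ on an $n$-element set $V$ assigns a weight $w_e\ge0$ to each $e\subseteq V$ with $|e|\le r$. Write $w(U)=\sum_{e\subseteq U}w_e$.

- **Densest $k$-Subhypergraph (D$k$SH):** maximize $w(U)$ subject to $|U|\le k$.
- **Set-Union Knapsack:** given costs $c_v\ge0$ and a budget $B$, maximize $w(U)$ subject to $c(U)\le B$. The case $r=2$ is Quadratic Knapsack.
- **Minimum $p$-Union (M$p$U):** in an unweighted hypergraph, find a smallest vertex set containing at least $p$ hyperedges.

A function $f$ is *$r$-decomposable supermodular* if $f(S)=\sum_i f_i(S\cap V_i)$, where $|V_i|\le r$ and each $f_i$ is nonnegative and supermodular. Chen, Hu, Wang and Ye [CHWY] gave an $O(n^{(r-1)/2})$-approximation for maximizing a monotone function of this kind under a cardinality constraint. They obtained the same ratio when $S$ must also be connected in the graph formed by making each $V_i$ a clique, and they asked about knapsack and matroid constraints. Their problem contains D$k$SH, whose approximability is the underlying open question.

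### Previous work

For graphs, the log-density method gives ratio $O(n^{1/4+\varepsilon})$ for D$k$SH [BCCFV] and $O(n^{3-2\sqrt2+\varepsilon})$ for M$p$U [CDK]. For rank $r$, the method predicts the exponents
$$\frac{r-1}{4}\qquad\text{and}\qquad\frac{\sqrt r-1}{\sqrt r+1}.$$

Chlamtáč and Manurangsi [CM] proved integrality gaps with exactly these exponents for $\tilde\Omega(\log n)$ rounds of Sherali–Adams. The same exponents are lower bounds for all polynomial-time algorithms under the Hypergraph Dense-versus-Random conjecture of Chlamtáč, Dinitz and Makarychev [CDM]. In that conjecture, take log-density $(r-1)/2$ with $k=n^{1/2}$, and log-density $\sqrt r-1$ with $k=n^{1/(\sqrt r+1)}$, respectively.

As [CM] point out, no matching worst-case algorithm was known for any $r\ge3$. The table lists the best previous exponents of $n$ that we know of, omitting additive $\varepsilon$'s.

| Problem | Previous exponent | This paper |
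|---|---|---|
| D$k$SH, $r=3$ | $0.698$ [CDKKR]; $0.618$ announced in [BGK] | $1/2$ |
| D$k$SH, general $r$ | $\frac{r-1}{2}-\frac1{2r}$ [T2] | $(r-1)/4$ |
| M$p$U, $r=3$ | $2/5$ [CDKKR] | $2-\sqrt3\approx0.268$ |
| Quadratic Knapsack | $2/5$ [T1] | $1/4$ |
| Set-Union Knapsack | $\frac23\big(r-1-\frac{2r-2}{r^2+r-1}\big)$ [T2] | $(r-1)/4$ |
| Supermodular, with or without connectivity | $(r-1)/2$ [CHWY] | $(r-1)/4$ |
| Densest connected $k$-subgraph | $1/2$ [CHWY]; $2/5$ unweighted [CHW] | $1/4$ |
| Degree-$r$ form with nonnegative coefficients, on the sphere | $\frac r4-\frac12$ [BGGLT] | $0$ |

In terms of the number $m$ of hyperedges, M$p$U also has an $O(m^{1/4+\varepsilon})$-approximation [CDM].

### Results

Throughout, $r\ge2$ and $\varepsilon>0$ are constants and numerical inputs are rational. All our algorithms are deterministic and run in polynomial time. For $a\in[0,1]$ put
$$\gamma_r(a)=\max\Big\{0,\ \frac{(r-1)(1-a)^2}{4}-a\Big\}.$$

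**Theorem 1.** Given a Set-Union Knapsack instance of rank $r$ with budget $B$ and optimum $\mathrm{OPT}$, and an integer $t=n^a\in[1,n]$, one can find $U$ with
$$c(U)\le tB\qquad\text{and}\qquad w(U)=\Omega\big(n^{-\gamma_r(a)-\varepsilon}\big)\,\mathrm{OPT}.$$

**Corollary 2.** In rank $r$, D$k$SH and Set-Union Knapsack have $O(n^{(r-1)/4+\varepsilon})$-approximations, and M$p$U has an $O(n^{(\sqrt r-1)/(\sqrt r+1)+\varepsilon})$-approximation.

**Theorem 3.** A monotone $r$-decomposable supermodular function can be maximized within a factor $O(n^{(r-1)/4+\varepsilon})$ in each of the following settings:

- (a) under a cardinality or knapsack constraint, given only $r$ and a value oracle;
- (b) over connected sets of size at most $k$, given the decomposition.

**Theorem 4.** Fix $p_1,\dots,p_r\in[1,\infty]$. For a tensor $A$ of order $r$ with nonnegative entries, $\max\{A(y^1,\dots,y^r):\|y^i\|_{p_i}=1\}$ has an $O(n^\varepsilon)$-approximation. So does the maximum over the unit sphere of a degree-$r$ form with nonnegative coefficients.

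For the last result, let $\mathcal I_1,\dots,\mathcal I_r$ be downward-closed families on $V$ that contain all singletons. Let $\mathrm{rk}_i(W)$ be the largest size of a member of $\mathcal I_i$ inside $W$. Given $i$ and $W$, an oracle returns such a member of size at least $\mathrm{rk}_i(W)/\rho$, where $\rho$ is a constant.

**Theorem 5.** Given nonnegative weights on $V^r$, the maximum weight of $S_1\times\dots\times S_r$ with $S_i\in\mathcal I_i$ has an $O(n^{r/4+\varepsilon})$-approximation. Even for $\rho=1$, no randomized algorithm making polynomially many queries achieves ratio $O(n^{r/4-\varepsilon})$.

For $r=2$ with unit costs, Corollary 2 recovers the known bounds. Our running times are $n^{C}$ with $C$ doubly exponential in $\mathrm{poly}(r/\varepsilon)$, so the algorithms are not practical.

### Method

We build a polynomial-size family of edge sets by a single operation: keep the edges of one set whose $i$-th vertex occurs in another set. For every hidden edge set $P$, the family contains a nested chain that, in geometric mean, has about as many edges as $P$ and no more vertices (Lemma 7). Rounding each member of the chain loses $n^{1/4}$ per coordinate. Packing small dense sets together removes the loss for one coordinate.

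Growing sets through neighborhoods of guessed vertices goes back to [BCCFV]. In place of their caterpillars we use a chain modelled on the Harder–Narasimhan filtration [HN]. Bucketing weights and costs, and accumulating small dense sets, are standard [FKP, CDKKR, T1].

**Conventions.** We assume that $n$ is large in terms of $r$ and $\varepsilon$, since bounded $n$ is trivial. The notations $\tilde O$ and $\tilde\Omega$ hide polylogarithmic factors in $n$. For a nonempty set $X$, write
$$\langle X\rangle=\log_n|X|.$$

## 2. The chain lemma

Call the elements of $V^r$ *edges*. For $F\subseteq V^r$, let $\pi_iF=\{x_i:x\in F\}$. The *$i$-degree* of $v$ in $F$ is $|\{x\in F:x_i=v\}|$. Put $L=\lceil r\log_2n\rceil+1$ and $K=2L^{r+1}$.

A nonempty set $F$ is

- *$c$-regular* if, for each $i$, all $i$-degrees are at most $c|F|/|\pi_iF|$;
- *thick* if, for each $i$, every $v\in\pi_iF$ has $i$-degree at least $|F|/(L|\pi_iF|)$.

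**Lemma 6.** Let $X\subseteq V^r$ be nonempty.

- (a) $X$ can be partitioned in polynomial time into at most $K$ sets, each $K$-regular.
- (b) $X$ has a thick subset of size at least $|X|/2$.

*Proof.* (a) Label $x\in X$ by the $r$ dyadic intervals $[D_i,2D_i)$ that contain the $i$-degrees of its vertices $x_i$ in $X$. The largest label class $G$ has $|G|\ge|X|/L^r$ and $|\pi_iG|\le|X|/D_i$. Its $i$-degrees are therefore less than $2D_i\le2L^r|G|/|\pi_iG|$. Remove $G$ and repeat. After $L^{r+1}$ rounds, at most $n^re^{-L}<1$ edges remain.

(b) Choose a nonempty $Q\subseteq X$ maximizing $|Q|/\prod_i|\pi_iQ|^{1/L}$. The denominator always lies in $[1,2]$, so $|Q|\ge|X|/2$. Let $v\in\pi_iQ$ have $i$-degree $D$, and put $N=|\pi_iQ|$. If $N=1$, then $D=|Q|$. Otherwise, compare $Q$ with the set obtained by deleting these $D$ edges. Maximality gives
$$1-\frac D{|Q|}\le\Big(1-\frac1N\Big)^{1/L}\le1-\frac1{LN}.\qquad\square$$

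Define
$$F\ltimes_iG=\{x\in F:x_i\in\pi_iG\}.$$

Let $\Lambda$ be polylogarithmic in $n$. A *hierarchy of depth $d$* for $E\subseteq V^r$ is a sequence $\mathcal F_0\subseteq\dots\subseteq\mathcal F_d$ of families of $\Lambda$-regular subsets of $E$ with two properties.

- **(H1)** $\mathcal F_0$ contains every singleton subset of $E$, and $E$ is a union of at most $\Lambda$ members of $\mathcal F_0$.
- **(H2)** For $s<d$, $F,G\in\mathcal F_s$ and $i\in[r]$, the set $F\ltimes_iG$ is a union of at most $\Lambda$ members of $\mathcal F_{s+1}$.

Lemma 6(a) gives a hierarchy with $|\mathcal F_{s+1}|\le|\mathcal F_s|+r\Lambda|\mathcal F_s|^2$. For constant $d$ it is built in polynomial time. The next lemma holds for *every* hierarchy, a freedom we use later.

**Lemma 7 (chain lemma).** Fix an integer $q\ge2$ and let $d=(4rq^2+1)^q$. Take any hierarchy of depth $d$ for $E$ and any nonempty $P\subseteq E$. Then there are sets
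$$F_0\supseteq F_1\supseteq\dots\supseteq F_q$$
in $\mathcal F_d$, with $F_q$ a single edge of $P$, such that the following hold. Here $\mathbb E$ denotes the average over $j\in\{0,\dots,q-1\}$.

- (i) $\mathbb E\langle F_j\rangle\ge\langle P\rangle-1/q$.
- (ii) $\mathbb E\langle\pi_iF_j\rangle\le\langle\pi_iP\rangle+2/q$ for each $i$.
- (iii) $\mathbb E\big[\langle\pi_iF_j\rangle-\langle\pi_i(F_j\cap P)\rangle\big]\le1/4+2/q$ for each $i$.

*Proof.* Put $\lambda_j=j/q$ and $\delta=1/q^2$. For nonempty edge sets $F,Q$ define
$$\phi_j(F,Q)=\langle Q\rangle-\lambda_j\langle F\rangle\in[-r,r].$$

A *state* consists of hierarchy members $F_0\supseteq\dots\supseteq F_q$ and thick sets $P_0\supseteq\dots\supseteq P_q$, such that $P_j\subseteq F_j\cap P$, the set $F_q=P_q$ is a singleton, and
$$\phi_j(F_j,P_j)\ge\phi_j(F_{j-1},P_{j-1})\qquad(1\le j\le q).\tag{1}$$
For $j=q$ this holds automatically, because the left side is $0$ and the right side is at most $0$.

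For $0\le j<q$ and $i\in[r]$, define the nonnegative numbers
$$a_{ij}=\langle\pi_iF_j\rangle-\langle\pi_iF_{j+1}\rangle,\qquad b_{ij}=\langle\pi_iP_j\rangle-\langle\pi_iP_{j+1}\rangle.$$
Call the state *stable* if
$$b_{ij}\ge\lambda_ja_{ij}-\delta\qquad\text{for all }i,j.\tag{2}$$
We find a stable state by local improvement. This process is used only in the analysis.

*Initial state.* By (H1) and Lemma 6(b), there are $F_0\in\mathcal F_0$ and a thick $P_0\subseteq F_0\cap P$ with $|P_0|\ge|P|/(2\Lambda)$. Use this pair at all positions $j<q$, and any edge of $P_0$ at position $q$.

*Improvement.* Suppose all current sets $F_j$ lie in $\mathcal F_s$ with $s<d$, and (2) fails for some $i,j$. Then $j\ge1$, since $\lambda_0=0$. Let $X=F_j\ltimes_iF_{j+1}$. Regularity of $F_j$ gives
$$|X|\le|\pi_iF_{j+1}|\cdot\frac{\Lambda|F_j|}{|\pi_iF_j|}=\Lambda|F_j|\,n^{-a_{ij}}.$$
The set $X$ contains every edge of $P_j$ whose $i$-th vertex lies in $\pi_iP_{j+1}$. Thickness of $P_j$ therefore gives
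$$|X\cap P_j|\ge|\pi_iP_{j+1}|\cdot\frac{|P_j|}{L|\pi_iP_j|}=\frac{|P_j|\,n^{-b_{ij}}}{L}.$$

By (H2) and Lemma 6(b), there are a set $F'\subseteq X$ in $\mathcal F_{s+1}$ and a thick $P'\subseteq F'\cap P_j$ with $|P'|\ge|X\cap P_j|/(2\Lambda)$. For large $n$,
$$\phi_j(F',P')-\phi_j(F_j,P_j)\ \ge\ \lambda_ja_{ij}-b_{ij}-\log_n(2L\Lambda^2)\ \ge\ \delta/2.$$

Put $(F',P')$ at positions $j,\dots,q-1$, and put an edge of $P'$ at position $q$. The sets remain nested. Condition (1) is unchanged before $j$. At $j$ its left side has increased, and strictly between $j$ and $q$ it is an equality. So we again have a state, now in $\mathcal F_{s+1}$.

*Termination.* Each improvement increases the vector
$$\big(\lfloor2\phi_j(F_j,P_j)/\delta\rfloor\big)_{j=1}^{q-1}$$
lexicographically. Each entry takes at most $4rq^2+1$ values. Hence we reach a stable state after fewer than $d$ improvements. The set $P_0$ never changes.

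*Consequences.* For any numbers $z_0,\dots,z_q$ with $z_q=0$, summation by parts gives
$$\mathbb E z_j=\sum_{j=0}^{q-1}\lambda_{j+1}(z_j-z_{j+1}).\tag{3}$$

Condition (1) says that $\langle P_j\rangle-\langle P_{j+1}\rangle\le\lambda_{j+1}(\langle F_j\rangle-\langle F_{j+1}\rangle)$. Summing over $j$ gives $\langle P_0\rangle\le\mathbb E\langle F_j\rangle$. Since $|P_0|\ge|P|/(2\Lambda)$, this proves (i).

Next, $\sum_ja_{ij}\le1$ and $\sum_jb_{ij}=\langle\pi_iP_0\rangle\le\langle\pi_iP\rangle$. By (3) and (2),
$$\mathbb E\langle\pi_iF_j\rangle=\sum_j\lambda_{j+1}a_{ij}\le\sum_j\lambda_ja_{ij}+\frac1q\le\sum_jb_{ij}+\frac2q.$$
This proves (ii).

Finally, $\lambda_{j+1}(1-\lambda_j)\le1/4+1/q$, so
$$\mathbb E\big[\langle\pi_iF_j\rangle-\langle\pi_iP_j\rangle\big]=\sum_j\lambda_{j+1}(a_{ij}-b_{ij})\le\sum_j\lambda_{j+1}(1-\lambda_j)a_{ij}+q\delta\le\frac14+\frac2q.$$
Since $P_j\subseteq F_j\cap P$, this proves (iii). $\square$

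## 3. The main algorithm

**Proposition 8.** Given a nonempty $E\subseteq V^r$, integers $s_1,\dots,s_r\in[1,n]$ and an integer $t=n^a\in[1,n]$, one can find in polynomial time a set $Y\subseteq E$ with $|\pi_iY|\le4ts_i$ for all $i$, such that
$$|Y|\ge n^{-\gamma_r(a)-\varepsilon}|P|$$
for every $P\subseteq E$ satisfying $|\pi_iP|\le s_i$ for all $i$.

*Proof.* Put $k_i=ts_i$. Fix an integer $q\ge\max\{2,(2r+2)/\varepsilon\}$ and take $d$ from Lemma 7.

For each target $T\in\{1,\dots,|E|\}$ we run the two stages below. A run *succeeds* if it finds a set of more than $T$ edges whose $i$-th projection has size at most $4k_i$ for each $i$.

Call an edge set $F$ *large* if $|F|>2T$. Call coordinate $i$ *wide in $F$* if $|\pi_iF|>k_i$. A pair $(G,X)$ of hierarchy members is *bad* if $X\subseteq G$, the set $G$ is large, the set $X$ is not large, and
$$\frac{|X|}{|\pi_iX|}\ge\frac T{k_i}\qquad\text{for every }i\text{ that is wide in }G.\tag{4}$$

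**Stage 1: succeed, or build a hierarchy with no bad pair.**

We build the hierarchy level by level. At level $0$, partition $E$ by Lemma 6(a). At level $s+1$, partition in the same way each nonempty set $F\ltimes_iG$ with $F,G\in\mathcal F_s$. Call the parts *cells*.

Each cell is divided into a *bin*, initially empty, and the remaining *body*. The cell contributes its body and the parts that Lemma 6(a) produces from its bin. The family $\mathcal F_s$ consists of the singletons and the contributions of all cells of level at most $s$.

We maintain two invariants: each bin has at most $T$ edges, and only large cells have nonempty bins. A body thus contains at least half of its cell and is $2K$-regular. So the families form a hierarchy with $\Lambda=2K^2$, and every large member is a body.

While there is a bad pair $(G,X)$, choose a cell with body $G$ and move $X$ from its body into its bin. There are two cases.

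*The bin now has more than $T$ edges.* We claim that the bin is a success. It has at most $3T$ edges and is the disjoint union of the sets moved into it. Fix $i$. The body only shrinks, so $i$ is wide in the body for an initial period and never afterwards. By (4), each set $X$ moved during that period has $|\pi_iX|\le k_i|X|/T$. Together these sets use at most $3k_i$ vertices in coordinate $i$. All later sets lie in a single body whose $i$-th projection has size at most $k_i$. The total is at most $4k_i$, as claimed.

*The bin still has at most $T$ edges.* The invariants hold. Update the contribution of this cell, discard all higher levels, and rebuild them with empty bins.

To bound the number of moves, list the total bin sizes at levels $0,\dots,d$. Each move increases this vector lexicographically. It has constant length and polynomially bounded entries, so Stage 1 takes polynomial time.

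**Stage 2: trim each member.**

For each $F\in\mathcal F_d$, process $i=1,\dots,r$ in turn. Keep the (at most) $k_i$ vertices of highest current $i$-degree, and delete the edges whose $i$-th vertex is not kept. At least $|F|\prod_i\min\{1,k_i/|\pi_iF|\}$ edges survive. If more than $T$ survive, the run succeeds.

**Analysis of a failed run.**

Put $\tau=\log_nT$, $\beta_i=\log_ns_i$ and $\kappa_i=\log_nk_i=\beta_i+a$. Write $z_+=\max\{z,0\}$. After a failed run there is no bad pair, and
$$\langle F\rangle\le\tau+\sum_{i=1}^r(\langle\pi_iF\rangle-\kappa_i)_+\qquad\text{for all }F\in\mathcal F_d.\tag{5}$$

Let $P\subseteq E$ be nonempty with $|\pi_iP|\le s_i$ for all $i$. We show that
$$\langle P\rangle\le\tau+\gamma_r(a)+(2r+2)/q.\tag{6}$$

Take the chain of Lemma 7 for $P$. If $F_0$ is not large, then no $F_j$ is large, and (i) gives (6).

Otherwise, let $m$ be the first index for which $F_m$ is not large. It exists because $|F_q|=1$. The pair $(F_{m-1},F_m)$ is not bad, so some coordinate $\ell$ is wide in $F_{m-1}$ and satisfies $|F_m|/|\pi_\ell F_m|<T/k_\ell$. We claim that for *every* $j$,
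$$\langle F_j\rangle-\langle\pi_\ell F_j\rangle\le\tau-\kappa_\ell+\sum_{i\ne\ell}(\langle\pi_iF_j\rangle-\kappa_i)_++\frac1q.\tag{7}$$

For $j<m$, coordinate $\ell$ is wide in $F_j\supseteq F_{m-1}$, so (7) follows from (5). For $j\ge m$ we have $F_j\subseteq F_m$. The average $\ell$-degree $|F_j|/|\pi_\ell F_j|$ is then at most the maximum $\ell$-degree of $F_m$, which is at most $\Lambda T/k_\ell$. Since $\log_n\Lambda\le1/q$, (7) holds in this case too.

For $h\in[0,1]$ and $\kappa\ge0$ we have $(h-\kappa)_+\le h(1-\kappa)_+$. So (ii) gives
$$\mathbb E(\langle\pi_iF_j\rangle-\kappa_i)_+\le\Big(\beta_i+\frac2q\Big)(1-a-\beta_i)_+\le\frac{(1-a)^2}4+\frac2q.$$

Now average (7) over $j$, applying (i) and (ii) to its left side:
$$\langle P\rangle-\beta_\ell-\frac3q\ \le\ \tau-\beta_\ell-a+(r-1)\Big(\frac{(1-a)^2}4+\frac2q\Big)+\frac1q.$$
This implies (6).

**Output.** The run with $T=|E|$ fails. Let $T$ be the smallest target that fails. Output the set found for $T-1$, or a single edge if $T=1$. Then $|Y|\ge T$, and (6) completes the proof. $\square$

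### Proof of Theorem 1

We use induction on $r$. Rank $1$ is ordinary Knapsack, which has a $2$-approximation. Every solution collects $w_\emptyset$, so we ignore that weight. We may assume $B>0$.

*Expensive vertices.* Call $v$ expensive if $c_v>B/r$. An optimal solution has fewer than $r$ expensive vertices. For each expensive $v$ with $c_v\le B$, solve the rank-$(r-1)$ instance with budget $B-c_v$ and weights $w'_e=w_{e\cup\{v\}}$ for $e\not\ni v$, keeping $v$ as an isolated vertex. Then add $v$ to the answer. The total cost is at most $tB$.

If hyperedges through expensive vertices carry half of the optimum, one of these instances has optimum at least $\mathrm{OPT}/(2r)$. Since $\gamma_{r-1}\le\gamma_r$, we are done in that case. It remains to treat the instance in which all these hyperedges are deleted. We return the best solution found overall.

*Bucketing.* Every remaining hyperedge is feasible by itself. Discarding those of weight below $w_{\max}/(2n^r)$ therefore loses at most half of the optimum. Write each remaining hyperedge as one $r$-tuple, repeating a vertex if necessary.

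Let the *type* of $v$ be the largest power of two that is at most $\min\{n,B/c_v\}$, where $B/0=\infty$. A vertex of type $\sigma$ costs at most $B/\sigma$. Also, either $2\sigma>n$ or every such vertex costs more than $B/(2\sigma)$. So a feasible set has at most $\min\{n,2\sigma\}$ vertices of type $\sigma$.

Classify the tuples by the dyadic interval of their weight and by their vector of types $(\sigma_1,\dots,\sigma_r)$. There are $O(\log^{r+1}n)$ classes. Apply Proposition 8 to each class, with $s_i=\min\{n,2\sigma_i\}$ and accuracy $\varepsilon/2$. For some class, the output $Y$ has weight $\tilde\Omega(n^{-\gamma_r(a)-\varepsilon/2})\,\mathrm{OPT}$. Its vertices cost at most $\sum_i4ts_iB/\sigma_i\le8rtB$ in total.

*Meeting the budget.* Each of these vertices costs at most $B/r$. So they can be packed greedily into at most $16r^2+1$ groups, each of cost at most $tB/r$. Every edge of $Y$ lies in a union of at most $r$ groups. The best such union costs at most $tB$ and keeps at least a $(16r^2+1)^{-r}$ fraction of the weight of $Y$. $\square$

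### Proof of Corollary 2

For the maximization problems, take $t=1$.

For M$p$U, put $a^*=(\sqrt r-1)/(\sqrt r+1)$. Then $(r-1)(1-a^*)^2/4=a^*$, so $\gamma_r(a)=0$ for $a\in[a^*,1]$. Guess the optimal size $B\in[n]$, use unit costs, and take $t=\lceil n^{a^*}\rceil$.

Apply Theorem 1 repeatedly to the hyperedges not yet covered. If $u<p$ hyperedges are covered so far, the optimal set contains at least $p-u$ uncovered ones. The next call therefore covers $\Omega(n^{-\varepsilon})(p-u)$ more. Since $p=O(n^r)$, it suffices to make $O(n^\varepsilon\log n)$ calls, each adding at most $tB$ vertices. Rescale $\varepsilon$. $\square$

## 4. Supermodular functions and connectivity

### Proof of Theorem 3(a)

Suppose first that a decomposition is given. Define $w_e=\sum_{i:\,e\subseteq V_i}f_i(e)$. For $e\subseteq e'\subseteq V_i$, nonnegativity and supermodularity give
$$f_i(e)\le f_i(e)+f_i(e'\setminus e)\le f_i(e')+f_i(\emptyset).$$
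Since $w(S)=\sum_i\sum_{e\subseteq S\cap V_i}f_i(e)$ and $f$ is monotone,
$$f(S)\le w(S)\le2^r\big(f(S)+f(\emptyset)\big)\le2^{r+1}f(S).\tag{8}$$
So Corollary 2 applies. If exactly $k$ elements are required, pad the solution.

With only a value oracle, we find a decomposition by linear programming. Use a variable $g_R(e)\ge0$ for each $r$-subset $R\subseteq V$ and each $e\subseteq R$. Require that each $g_R$ be supermodular and that
$$\sum_Rg_R(S\cap R)=f(S)\qquad\text{whenever }|S|\le r.$$
This program has polynomial size. It is feasible: assign each $V_i$ to an $r$-set $R\supseteq V_i$, and let $g_R(e)$ be the sum of $f_i(e\cap V_i)$ over the indices assigned to $R$.

For any solution, both sides of the displayed equation are multilinear polynomials of degree at most $r$ in the indicator vector of $S$. Such polynomials are determined by their values on sets of size at most $r$. So the equation holds for all $S$. $\square$

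### Proof of Theorem 3(b)

Let $G$ be the graph of the decomposition. By (8), it suffices to maximize $w$, and we again ignore $w_\emptyset$. Every hyperedge of positive weight is a clique of $G$. We may assume $k\ge r$, since otherwise exhaustive search works.

We use two published results.

- **Sparse covers [AP].** For some $D=O(\log n)$, one can construct in polynomial time clusters $C\subseteq V$ with centers $z_C$ such that every closed neighborhood lies in a cluster, every vertex of $C$ is within distance $D$ of $z_C$, and every vertex lies in at most $D$ clusters.
- **Budgeted trees [JMP].** Given a graph with nonnegative edge lengths and vertex prizes, and a length budget, the maximum prize of a tree within the budget has a polynomial-time constant-factor approximation.

Let $\alpha=O(n^{(r-1)/4+\varepsilon/2})$. For each cluster $C$ and each power of two $s\le2k$, use Corollary 2 to compute an $\alpha$-approximate heaviest subset $U_{C,s}\subseteq C$ of size at most $s$.

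Give the edges of $G$ length $1$ and its vertices prize $0$. For each pair $(C,s)$, attach a new leaf of prize $w(U_{C,s})$ to $z_C$ by an edge of length $s$.

Let $S$ be an optimal connected set, and start from a spanning tree of $G[S]$. For each cluster $C$ meeting $S$, choose $s$ with $|S\cap C|\le s<2|S\cap C|$. Connect the leaf $(C,s)$ to $S$ by a path of length at most $D+s\le(D+2)|S\cap C|$. The resulting connected subgraph has length at most $k+(D+2)Dk$. Every clique lies in a cluster, so its prize is at least
$$\sum_Cw(S\cap C)/\alpha\ge w(S)/\alpha.$$

We can therefore find a tree of length $\tilde O(k)$ and prize $\Omega(w(S)/\alpha)$. Replace each new leaf $(C,s)$ in this tree by $U_{C,s}$, together with shortest paths from its vertices to $z_C$. This gives a connected set $U$ in $G$ of size $\tilde O(k)$. Each hyperedge is counted in the prizes of $O(\log^2n)$ leaves, so $w(U)=\tilde\Omega(w(S)/\alpha)$.

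Finally, take a walk in $G[U]$ that visits all of $U$ and has at most $2|U|$ vertices. Cut it into $\tilde O(1)$ segments of at most $\lfloor k/r\rfloor$ vertices. Each hyperedge in $U$ is a clique, so it lies in a *connected* union of at most $r$ segments. The best such union has at most $k$ vertices and weight $\tilde\Omega(w(U))$. $\square$

## 5. Nonnegative tensors: proof of Theorem 4

Let $y^1,\dots,y^r$ be optimal unit vectors, which we may take to be nonnegative. Their entries are at most $1$, and $\mathrm{OPT}\ge A_{\max}$, the largest entry of $A$.

The terms $A_x\prod_iy^i_{x_i}$ that are smaller than $A_{\max}/(2n^r)$ contribute at most $\mathrm{OPT}/2$ in total. In every other term, $A_x/A_{\max}$ and all the $y^i_{x_i}$ lie in $[1/(2n^r),1]$.

Classify those terms dyadically. Some class $P$, with $A_x\in[\omega,2\omega)$ and $y^i_{x_i}\in[\xi_i,2\xi_i)$, contributes $\tilde\Omega(\mathrm{OPT})$. The norm constraints give $\xi_i\le|\pi_iP|^{-1/p_i}$. Writing
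$$\Psi(F)=|F|\Big/\prod_i|\pi_iF|^{1/p_i},$$
we obtain $\mathrm{OPT}=\tilde O(\omega\Psi(P))$.

For each of the $O(\log n)$ possible values of $\omega$, build a hierarchy for $E=\{x:A_x\in[\omega,2\omega)\}$. For the right $\omega$, Lemma 7(i) and (ii) give a member $F$ with
$$\Psi(F)\ge n^{-(2r+1)/q}\,\Psi(P).$$
The normalized indicator vectors of $\pi_1F,\dots,\pi_rF$ have value at least $\omega\Psi(F)$. Try all members, with $q>(2r+1)/\varepsilon$.

A form with nonnegative coefficients can be written as $A(y,\dots,y)$ with $A\ge0$. Its maximum on the sphere is at most the optimum above with all $p_i=2$. Given nonnegative unit vectors $y^i$, the unit vector $y$ proportional to $\sum_iy^i$ satisfies $A(y,\dots,y)\ge r^{-r}A(y^1,\dots,y^r)$. $\square$

## 6. Oracle constraints: proof of Theorem 5

### The algorithm

Each single edge is feasible. So bucketing the weights as before reduces the problem to an unweighted set $E\subseteq V^r$, at a loss of $O(\log n)$.

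We refine the partition in Lemma 6(a). In a round with current set $X$, consider each coordinate $i$ and each dyadic class of $i$-degrees. Partition the vertices of that class into *blocks* from $\mathcal I_i$ by repeatedly calling the oracle on the uncovered vertices. Label a vertex by both its degree interval $[D_i,2D_i)$ and the dyadic interval $[b_i,2b_i)$ containing the size of its block.

Let $G$ be the largest class of edges with a common vector of labels. Let $W_i$ be the set of all vertices with the corresponding label in coordinate $i$. Then $|G|\ge|X|/L^{2r}$ and $|W_i|\le|X|/D_i$. As before, $G$ is $2L^{2r}$-regular, and
$$|\pi_iG|\ge\frac{|G|}{2D_i}\ge\frac{|W_i|}{2L^{2r}}.$$

When the first block of $W_i$ was chosen, all of $W_i$ was still uncovered. Hence $\mathrm{rk}_i(\pi_iG)\le\mathrm{rk}_i(W_i)\le2\rho b_i$. So $\pi_iG$ is covered by at most
$$|W_i|/b_i=\tilde O\big(|\pi_iG|/\mathrm{rk}_i(\pi_iG)\big)$$
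blocks. The best product of $r$ blocks is then a feasible solution containing
$$\tilde\Omega\Big(|G|\prod_i\frac{\mathrm{rk}_i(\pi_iG)}{|\pi_iG|}\Big)\tag{9}$$
edges. Remove $G$ and repeat. There are $\tilde O(1)$ rounds.

Build a hierarchy using this partition. Every member $G$, including each singleton, comes with a solution of value (9). Return the best of these solutions.

Let $P$ be the edge set of an optimal solution, and take its chain. By downward closure, $\mathrm{rk}_i(\pi_iF_j)\ge|\pi_i(F_j\cap P)|$. By Lemma 7(i) and (iii), the value (9) for some $F_j$ is $\tilde\Omega(n^{-r/4-(2r+1)/q}|P|)$. Take $q>(2r+1)/\varepsilon$.

### The lower bound

Let $V=[s^2]\times[s^2]$, so that $n=s^4$. Give weight $1$ to each tuple of the form
$$\big((u_1,u_2),(u_2,u_3),\dots,(u_r,u_1)\big)$$
and weight $0$ to all others. A *rectangle* is a set $A\times A'$ with $A,A'\subseteq[s^2]$ and $|A|=|A'|=s$. Put $b=\lceil(\log_2n)^2\rceil$, $M=2^b$ and $\eta=M^{-1/2}$. Indices $i$ are taken modulo $r$.

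In the *null instance*, each $\mathcal I_i$ is the downward closure of the singletons and $M$ independent uniformly random rectangles. Two independent random sides share at least $b$ points with probability at most $\binom sb s^{-b}\le1/b!$. Since $(2rM)^2/b!=o(1)$, with high probability every two sides share fewer than $b$ points. The product of sets $A_i\times A_i'$ has weight $\prod_i|A_i'\cap A_{i+1}|$. So every feasible solution then has weight at most $b^r$.

For the *planted instance*, choose fresh independent random $s$-sets $A_1,\dots,A_r$, and add $A_i\times A_{i+1}$ and its subsets to $\mathcal I_i$. The optimum is now at least $s^r=n^{r/4}$. Fix an exact oracle for the null instance. The planted oracle gives the same answer whenever that answer still has maximum size.

Fix $i$ and $W\subseteq V$. Let $\theta$ be the largest integer such that a random rectangle $R$ has $\Pr[|R\cap W|\ge\theta]>\eta$. With probability at least $1-e^{-\eta M}$, some null rectangle of $\mathcal I_i$ meets $W$ in at least $\theta$ points. Since $r2^ne^{-\sqrt M}=o(1)$, with high probability this holds for all $i$ and $W$ at once.

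Fix a null instance with both properties, and fix the algorithm's random choices. Any given query has a different answer in the planted instance with probability at most $\eta$. Append to the algorithm $r$ further queries, one on each of its output sets. Apply a union bound along its run on the null instance. Since $\eta=n^{-\omega(1)}$, the two runs coincide with probability $1-o(1)$.

When they coincide, the appended queries show that an output feasible in the planted instance is also feasible in the null instance. Its weight is thus at most $b^r$, and the ratio is at least $n^{r/4}/b^r=n^{r/4-o(1)}$. $\square$

Theorem 5 covers matroid constraints in the multilinear form, with one independent set per coordinate. We leave open whether the exponent $(r-1)/4$ can be attained when a single set must be independent in a general matroid.
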